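\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\BB}{\mathcal B}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\AAA}{\mathcal A}
\newcommand{\RRR}{\mathcal R}
\newcommand{\SSS}{\mathcal S}
\newcommand{\SM}{\mathcal{SM}}
\newcommand{\tJ}{\mathbf J}
\newcommand{\ecc}{\mathbf e}
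\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Transverse homoclinic orbits and normally hyperbolic invariant
laminations at the mean motion resonances of the RP3BP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct normally hyperbolic invariant laminations (NHIL) along the interior
mean motion resonances of the Restricted Planar Elliptic 3 Body Problem, with no
numerical hypothesis.

Guardia, Kaloshin, Mart\'in and Rold\'an obtained such a lamination at the
Kirkwood gap $3:1$, assuming that the circular problem has hyperbolic resonant
periodic orbits with transverse homoclinic orbits. We prove that these orbits
exist at every prograde interior resonance $p:q$, for every resonant Jacobi
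constant below the critical value $-3/2$ and every sufficiently small mass ratio.
We also describe the skew-shift on the lamination to any order in the
eccentricity of Jupiter.

The splitting of separatrices is exponentially small. We detect it by writing
the averaged potential as a positive superposition of Poisson kernels and
following complex orbits past its two logarithmic singularities.
\end{abstract}

\tableofcontents

\section{Introduction}

In the Restricted Planar Elliptic 3 Body Problem (RPE3BP), a massless Asteroid is
attracted by the Sun and Jupiter, which have masses $1-\mu$ and $\mu$ and move on
Keplerian ellipses of eccentricity $e_0$. The Asteroid is at the mean motion
resonance $p:q$ if it makes $p$ revolutions while Jupiter makes $q$. The Kirkwood
gaps of the Asteroid belt lie at such resonances, for instance at $3:1$, $5:2$,
$7:3$ and $2:1$.

Identify $\RR^2$ with $\CC$. Let $x_0(t;e_0)$ be the relative position of the
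primaries, with semimajor axis $1$, period $2\pi$ and pericenter on the positive
real axis at $t=0$. In rotating coordinates the Hamiltonian is
\begin{equation}\label{eq:H}
\mathcal H=\frac{|\by|^2}2-\frac{1-\mu}{|\bx+\mu x_0e^{-it}|}
-\frac{\mu}{|\bx-(1-\mu)x_0e^{-it}|}-(\bx_1\by_2-\bx_2\by_1).
\end{equation}
For $e_0=0$ we get the circular problem (RPC3BP). It is autonomous, and its
Hamiltonian $J$ is the Jacobi constant.

Guardia, Kaloshin, Mart\'in and Rold\'an \cite[Theorem 1.4]{GKMR} built a NHIL
for \eqref{eq:H} at the resonance $3:1$, for the Sun--Jupiter value of $\mu$ and
small $e_0$. Their work on stochastic Arnold diffusion \cite{GKMR2} is based on
it. The theorem is conditional. It assumes \cite[Ansatz 0]{GKMR}, which asserts
that the RPC3BP has hyperbolic resonant periodic orbits with two transverse
homoclinic orbits, and which is checked by floating point computations. The
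obstacle to a perturbative proof is that the angle between the invariant
manifolds is exponentially small in $\sqrt\mu$. In this paper we prove the
existence of transverse homoclinic orbits, and hence of the NHIL, for all small
$\mu$.

\subsection{Main results}

Fix coprime integers $p>q\ge1$ and put $\nu=q/p$, $a=\nu^{2/3}$. For $\mu=0$, the
prograde resonant ellipses of eccentricity $\ecc\in(0,1)$ have Jacobi constant
$\tJ=-\frac1{2a}-\sqrt{a(1-\ecc^2)}$. We consider all those with $\tJ<-3/2$, which
is the range where the Hill region around the Sun is bounded. They fill the
nonempty interval
\[
\JJ_{p:q}=\Big(-\frac1{2a}-\sqrt a,\ \min\Big\{-\frac32,-\frac1{2a}\Big\}\Big).
\]
For $3:1$ it is $(-1.733\ldots,-1.5)$, that is, $0<\ecc<0.748\ldots$

\begin{theorem}\label{thm:hom}
Let $\KK\subset\JJ_{p:q}$ be a compact interval. There exists $\mu_0>0$ such that,
for every $\mu\in(0,\mu_0)$ and every $\tJ\in\KK$, the RPC3BP has the following
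properties in the level $J=\tJ$.
\begin{enumerate}
\item There is a hyperbolic periodic orbit $\lambda_\tJ$ of period
$2\pi q+\OO(\mu)$, analytic in $(\mu,\tJ)$.
\item On each side of the resonance, the branches of $W^u(\lambda_\tJ)$ and
$W^s(\lambda_\tJ)$ do not coincide. They cross along a primary symmetric
homoclinic orbit, with contact of finite odd order.
\item On each side of the resonance, $\lambda_\tJ$ has infinitely many transverse
homoclinic orbits.
\end{enumerate}
Along all these orbits the osculating semimajor axis is $a+\OO(\sqrt\mu)$.
\end{theorem}

No parameter values are excluded. Every $\tJ<-3/2$ belongs to some $\JJ_{p:q}$
(take $a$ slightly larger than $-1/(2\tJ)$), so the Birkhoff--Smale theorem gives
the following.

\begin{corollary}
For every $\tJ<-3/2$ and all small enough $\mu>0$, the component of $\{J=\tJ\}$
around the Sun contains a compact collision-free invariant set of the RPC3BP with
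positive topological entropy.
\end{corollary}

We turn to the elliptic problem. Let $I=-J$ and $s=t\bmod2\pi$. Let $\sigma$ be
the shift on $\Sigma=\{0,1\}^\ZZ$, which carries the distance
$2^{-\min\{|k|:\,\omega_k\neq\omega'_k\}}$. As in \cite{GKMR}, a NHIL is a union
of leaves indexed by $\omega\in\Sigma$ and permuted according to $\sigma$, with an
invariant splitting into the tangent bundle of the leaves and two bundles whose
contraction and expansion dominate the tangential rates. The \emph{separatrix map}
$\SM_{e_0}$ follows one of two homoclinic orbits and then makes $n$ turns near the
periodic orbit (see Section~\ref{sec:NHIL}).

\begin{theorem}\label{thm:NHIL}
Fix any $\mu\in(0,1/2]$ and an integer $l\ge3$. Assume that for
$I\in[I_-,I_+]$ the RPC3BP has a hyperbolic periodic orbit with two distinct
transverse homoclinic orbits, all collision-free and continuous in $I$. Then for
every large $n$ there are $e_*>0$ and functions
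\[
\Xi_\omega(I,E),\quad\mathcal I_\omega(I,E),\quad\mathcal T_\omega(I,E),\qquad
\omega\in\Sigma,\quad I\in[I_-,I_+],\quad E\in\CC,\ |E|\le e_*,
\]
of class $C^l$ in $(I,E)$ and Lipschitz in $\omega$ for the $C^l$ norm, with
$\mathcal I_\omega(I,0)=0$, such that the following holds for $0\le e_0\le e_*$.
\begin{itemize}
\item The map $\iota(\omega,I,s)=(\Xi_\omega(I,e_0e^{is}),I,s)$ embeds
$\Sigma\times[I_-,I_+]\times\TT$ as a NHIL of $\SM_{e_0}$. Its distance to the
homoclinic channels is exponentially small in $n$.
\item The lamination is weakly invariant: $\SM_{e_0}\circ\iota=\iota\circ\mathcal F$
whenever the new action lies in $[I_-,I_+]$, where
\[
\mathcal F(\omega,I,s)=\big(\sigma\omega,\ I+\mathcal I_\omega(I,e_0e^{is}),\
s+\mathcal T_\omega(I,e_0e^{is})\big).
\]
\end{itemize}
In particular, for $k\le l$, the coefficient of $e_0^k$ in each of the three
functions contains only the $s$-harmonics $-k,-k+2,\dots,k$.
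\end{theorem}

This extends \cite[Theorems 1.4 and 4.5]{GKMR}, which give $C^3$ leaves and the
harmonics up to order two, under a non-resonance condition on the period that is
not needed here. Transverse homoclinic orbits persist when $\tJ$ varies slightly.
Hence Theorems~\ref{thm:hom} and~\ref{thm:NHIL} and the compactness of $\KK$ give
our main result.

\begin{theorem}\label{thm:main}
Let $p:q$ be any interior resonance, $\KK\subset\JJ_{p:q}$ a compact interval and
$0<\mu<\mu_0$. Then $\KK$ is covered by the interiors of finitely many intervals of
Jacobi constants over each of which, for all small enough $e_0$, the RPE3BP has a
NHIL as in Theorem~\ref{thm:NHIL}. The orbits on these laminations have semimajor
axis $a+\OO(\sqrt\mu)$.
\end{theorem}

\begin{remark}
The proof gives no value for $\mu_0$, so we do not claim that it covers
$\mu=0.95387536\times10^{-3}$. Nor does it cover the part $\tJ\geq-3/2$ of the
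interval $[-1.581,-1.485]$ considered in \cite{GKMR}. We do not assert that the
primary homoclinic orbits are always transverse: tangencies are observed in
\cite[Table 1]{GKMR}, and this is why Theorem~\ref{thm:main} uses several
intervals. The conditions in \cite[Ansatz 2]{GKMR}, which are needed in
\cite{GKMR2} but not for the NHIL, are not studied here.
\end{remark}

For larger $\mu$ or $\tJ$, transversality is reduced, off a negligible set, to a
condition that involves no exponentially small quantity.

\begin{proposition}\label{prop:cont}
Let $\mathcal U$ be a connected open set of parameters $(\mu,\tJ)$ that meets
$(0,\mu_0)\times\KK$. Assume that over $\mathcal U$ the orbit $\lambda_\tJ$
continues as a hyperbolic periodic orbit, and that one of its primary homoclinic
orbits continues as a transverse intersection of $W^u(\lambda_\tJ)$ with the fixed
curve of the reversor $(\bx,\by)\mapsto(\bar\bx,-\bar\by)$, both without
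collisions. Then $\lambda_\tJ$ has infinitely many transverse homoclinic orbits
for all $(\mu,\tJ)$ outside a proper analytic subset of $\mathcal U$.
\end{proposition}

\subsection{Literature}

The question of whether resonant separatrices split goes back to Poincar\'e. The
closest analytic work is that of Viswanath \cite{V}. He obtained the scaled return
map at a mean motion resonance and proved that homoclinic points exist, under a
hypothesis on the averaged potential (his Assumption A) which holds for small
$\ecc$. He left their transversality open. Proposition~\ref{prop:V} below proves
Assumption A on all of $\JJ_{p:q}$. In \cite{FGKR,GKMR}, transversality is checked
numerically.

Exponentially small upper bounds for near-identity maps are due to Fontich and
Sim\'o \cite{FS}. Lower bounds usually come from asymptotic formulas, following
Lazutkin; see \cite{Gel,BFGS}. In the restricted problem such formulas are known
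near parabolic infinity \cite{GMS,HW} and near $L_3$ \cite{BGG}. From this theory
we take the use of time--energy variables near the complex singularities of the
separatrix, but we derive no asymptotic formula. Our argument is closer in spirit
to Ushiki's theorem \cite{U} that automorphisms of $\CC^2$ have no saddle
connections. That theorem does not apply here, since our return map is
multivalued.

The path in Lemma~\ref{lem:path} is modelled on the one used for Kapteyn series in
\cite[\S8.5]{W}. The passage from an odd contact to transverse homoclinic orbits
is due to Conley \cite{Co} and Churchill and Rod \cite{CR}. NHILs were introduced
in \cite{HPS} and applied to Arnold diffusion in \cite{GT}. We construct them from
Moser's normal form and gluing maps, as in \cite{GKMR}, together with Shilnikov's
cross form and a graph transform.

\subsection{Steps of the proof}

\begin{enumerate}
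\item The return map is close to the time-$\eps$ map of a pendulum with potential
$V$, where $\eps\sim\sqrt\mu$. We show that $V$ is a positive superposition of
Poisson kernels (Section~\ref{sec:frame}).
\item We continue the return map to a complex domain that comes close to two
logarithmic singularities of $V$ (Section~\ref{sec:complex}).
\item A complex orbit passing near one of them undergoes an energy jump of order
one. On a saddle connection, the other singularity would have to undo the jump.
This forces the travel time between the two to be independent of the energy,
which is false (Section~\ref{sec:split}).
\item We build the NHIL, treating $E=e_0e^{is}$ as a central variable
(Section~\ref{sec:NHIL}).
\end{enumerate}

\section{The resonant framework}\label{sec:frame}

In Sections~\ref{sec:frame}--\ref{sec:split}, the objects associated to the limit
$\mu=0$ depend continuously on $\tJ\in\JJ_{p:q}$. Compact sets and paths chosen for
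one value of $\tJ$ serve for nearby values, so the estimates are locally uniform
in $\tJ$.

\subsection{Coordinates and the return map}

Put $z=\bx+\mu$, $w=\bar z$, $r=|z|$, $\bp=\by+i\mu$ and $m=1-\mu$. Consider the
osculating ellipse of $(z,\bp)$ for the central mass $m$. Denote its semimajor
axis, eccentricity, mean motion and angular momentum by $\tilde a$, $\tilde\ecc$,
$\tilde n=(m/\tilde a^3)^{1/2}$ and $G$. Let $g$ be the argument of the aphelion in
the rotating frame, and $\phi$ the eccentric anomaly \emph{measured from the
aphelion}. Then
\begin{gather}
z,w=\tilde a\,e^{\pm ig}\big(\cos\phi+\tilde\ecc\pm i\sqrt{1-\tilde\ecc^2}\sin\phi\big),
\qquad r=\tilde a(1+\tilde\ecc\cos\phi),\notag\\
J=-\frac m{2\tilde a}-G-\mu R-\frac{\mu^2}2,\qquad
R=\frac1{\sqrt{(1-z)(1-w)}}-\frac{z+w}2.\label{eq:J}
\end{gather}
For complex values of the variables, $z$, $w$, $r$ are defined by these formulas,
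and $zw=r^2$.

Fix an odd multiple $\phi_0$ of $\pi$ such that
\begin{equation}\label{eq:phi0}
\pi+\nu\phi_0\notin[0,2\pi/p]\pmod{2\pi}.
\end{equation}
It exists because the left hand side takes $p$ equally spaced values, one of which
is $3\pi/2$ if $p=2$. From now until Section~\ref{sec:NHIL}, $t$ denotes the
Keplerian time
\[
t=\nu\phi_0+\frac{\phi-\phi_0+\tilde\ecc\sin\phi}{\tilde n},\qquad\text{and we set}\qquad
\theta=g+t,\quad Y=2\pi\Big(q-\frac p{\tilde n}\Big).
\]
The vector $X=(\theta,Y,G)$ is constant along the rotating Kepler flow. With $\phi$
as independent variable, the RPC3BP becomes
\begin{equation}\label{eq:ode}
\frac{dX}{d\phi}=\frac{\mu\,\mathbf c\,\nabla R}{1+\mu\,\mathbf c_0\nabla R},
\qquad\nabla R=(\pa_zR,\pa_wR),
\end{equation}
and the $G$-component of the numerator is $\mu\,\pa_\theta R\,\pa_\phi t$.

The matrices $\mathbf c,\mathbf c_0$ are entire in $(\phi,\theta)$ and holomorphic
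for $(Y,G,\mu)$ near $(0,G_0,0)$, where $G_0=\sqrt{a(1-\ecc^2)}$. In particular,
the complex zeros of $r$ are not singular for \eqref{eq:ode}. Indeed, the Kepler
flow has $r\dot\phi=\tilde n\tilde a$, and the perturbation adds
$\mu\,r\,\pa_\bp f\cdot\nabla R$ to $r\dot f$ for any function $f$. The vector
$r\bp$ is entire. Hence so is $r\pa_\bp f$ when $f$ is the Kepler energy, $G$, a
component of the Laplace vector, or
$\tilde\ecc e^{i\phi}=r/\tilde a-1-i\langle z,\bp\rangle/\sqrt{m\tilde a}$. These
functions determine $X$ and $\phi$.

Scale
\[
\eps=2\pi q\sqrt{3a\mu},\qquad Y=\eps y .
\]
We use $(\theta,y)$ as coordinates on the section $\{\phi=\phi_0,\ J=\tJ\}$, where
$G$ is determined by \eqref{eq:J}. Let $\PP$ be the first return map and
$P=\PP^p$. To compute $P$, one integrates \eqref{eq:ode} from $\phi_0$ to
$\phi_0+2\pi p$ and then replaces $\theta$ by $\theta+Y$.

\subsection{The averaged potential}

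For $X=(\theta,0,G_0)$ and $\mu=0$ we have $z=e^{i\theta}z_0(\phi)$ and
$w=e^{-i\theta}w_0(\phi)$. With $\eta=\sqrt{1-\ecc^2}$ and $\beta=\ecc/(1+\eta)$,
\begin{equation}\label{eq:w0}
w_0=\frac{a\ecc}2\,\frac{(1+\beta e^{i\phi})^2}{\beta e^{i\phi}}\,e^{it},\qquad
t=\nu(\phi+\ecc\sin\phi),\qquad r=a(1+\ecc\cos\phi).
\end{equation}
Since $w_0(\phi+2\pi)=e^{2\pi i\nu}w_0(\phi)$, the term $z+w$ has zero average, and
the average of $R$ is
\[
V(\theta)=\frac1{2\pi q}\int_{\phi_0}^{\phi_0+2\pi p}
\frac{dt}{\sqrt{(1-e^{i\theta}z_0)(1-e^{-i\theta}w_0)}} .
\]
Let $\SSS=\{\phi\in\CC:\ r^2\notin[1,\infty)\}$.

\begin{lemma}\label{lem:path}
Let $\tJ\in\JJ_{p:q}$. Then $a(1+\ecc)<1$, so $\SSS$ is the plane slit along
vertical half-lines in $\Re\phi\in\pi\ZZ$, and is simply connected. There is an arc
$\Gamma_0\subset\SSS$ from $-\pi+i\log\beta$ to $\pi+i\log\beta$, symmetric under
$\phi\mapsto-\bar\phi$, with midpoint $\phi_*\in i\RR$, such that:
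\begin{enumerate}
\item Along the first half of $\Gamma_0$, $w_0$ is real and increases from $0$ to
$w_*=w_0(\phi_*)<1$. The point $\phi_*$ is a nondegenerate critical point of $w_0$.
\item On the segment $[0,\phi_*]$ we have $0<r<1$ and $w_0\ge w_*$.
\item For every $\xi\in[0,1]$, the form $\Re\big(dt/\sqrt{1-\xi r^2}\big)$ is
positive in the interior of both halves of $\Gamma_0$.
\end{enumerate}
\end{lemma}

This lemma is proven in Section~\ref{sec:path}.

\begin{proposition}\label{prop:V}
There is a finite positive measure $\mathfrak m\ne0$ on $(0,w_*^p]$ such that
\begin{equation}\label{eq:poisson}
V(\theta)=\int\frac{1-\rho^2}{1-2\rho\cos p\theta+\rho^2}\,d\mathfrak m(\rho).
\end{equation}
In particular, modulo $2\pi/p$, the only real critical points of $V$ are a
nondegenerate maximum at $0$ and a nondegenerate minimum at $\pi/p$.
\end{proposition}

\begin{proof}
We have $(1-z)^{-1/2}=\sum c_jz^j$ with
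$c_j=\frac1\pi\int_0^1\xi^j(\xi(1-\xi))^{-1/2}d\xi$. So, for $k\ge0$, the
coefficient of $e^{-ik\theta}$ in the integrand of $V$ is
\[
w_0^k\sum_{j\ge0}c_jc_{j+k}r^{2j}=\frac1\pi\int_0^1
\frac{(\xi w_0)^k}{\sqrt{1-\xi r^2}}\,\frac{d\xi}{\sqrt{\xi(1-\xi)}} .
\]
Its average vanishes unless $p$ divides $k$. In that case it is $2\pi$-periodic and
holomorphic in $\SSS$, and we may integrate over $\Gamma_0$. The two halves of
$\Gamma_0$ give conjugate contributions. Hence the Fourier coefficient of $V$ is
$\int\rho^{k/p}d\mathfrak m$, where $\mathfrak m$ is the image under
$\rho=(\xi w_0)^p$ of the positive measure
\[
\frac1{2\pi^2\nu}\,\frac{d\xi}{\sqrt{\xi(1-\xi)}}\,\Re\frac{dt}{\sqrt{1-\xi r^2}}
\qquad\text{on }[0,1]\times\Gamma_0 .
\]
Since $V$ is real, summing the Fourier series gives \eqref{eq:poisson}.
\end{proof}

\subsection{The steepest descent path: Proof of Lemma~\ref{lem:path}}\label{sec:path}

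Write $G=G_0>0$, $A=1/a>1$ and $C=A+2G=-2\tJ>3$. The variable
\[
v=\sqrt A\,\frac{1-\beta e^{i\phi}}{1+\beta e^{i\phi}}
\]
maps the strip $-\pi<\Re\phi<0$ onto the upper half-plane, and $i\RR$ onto
$(-\sqrt A,\sqrt A)$. Put $Q=v^3-Cv+2$ and $N=v-r$. From \eqref{eq:w0},
\begin{equation}\label{eq:v}
r=\frac{2(1-Gv)}{A-v^2},\quad N=\frac{-Q}{A-v^2},\quad
d\log w_0=\frac{2N\,dv}{A-v^2},\quad dt=\frac{ir}N\,d\log w_0 .
\end{equation}
We have $Q(0)>0$, $Q(1)<0$ and $Q(\pm\sqrt A)=2(1\mp\eta)>0$. So $Q$ has two simple
zeros $0<r_1<1<r_2<\sqrt A$, and a third one below $-\sqrt A$. At these zeros
$r=v$.

Let $\phi_*\in i\RR$ correspond to $v=r_1$. On $i\RR$ the function $r$ increases
with $|\phi|$, so $a(1+\ecc)\le r\le r_1<1$ on $[0,\phi_*]$. This segment therefore
corresponds to a part of $(-\sqrt A,r_2)$. On that interval $w_0$ is positive and
has its minimum at $r_1$. This proves item 2 and gives $w_*\le w_0(0)=a(1+\ecc)<1$.

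Consider the curve which leaves $r_1$ vertically into the upper half-plane, and
along which $w_0$ is real and decreasing. Parameterize it by $x=\log(w_*/w_0)>0$,
and denote $d/dx$ by a prime. By \eqref{eq:v},
\begin{equation}\label{eq:descent}
v'=-\frac{A-v^2}{2N},\qquad r'=-\frac{vr-G}N,\qquad (N^2)'=v^2+2vr-C .
\end{equation}

\emph{Step 1: $v$ and $N$ stay in the open first quadrant.} The identity
\[
vr=2G+\frac{1-\eta}{\sqrt A-v}-\frac{1+\eta}{\sqrt A+v}
\]
shows that $\Im(vr)>0$ when $\Im v>0$. Thus, while $v$ is in the open quadrant,
$\Im N^2$ increases from $0$. Since $\arg N\to\pi/2$ as $x\to0$, $N$ is in the open
quadrant too.

The curve cannot reach the boundary of the quadrant. On the positive imaginary
axis, $\arg w_0=\nu(\Re\phi+\sin\Re\phi)\in(-\pi,0)$. On $(\sqrt A,\infty)$,
$\arg w_0=\pi(1-\nu)$. The segment $[0,\sqrt A)$ belongs to the level set
$\arg w_0=0$, so it could only be met at $r_1$ or $r_2$, where $w_0\ge w_*$.
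Finally, $\Im N<0$ near the pole $\sqrt A$ in the upper half-plane.

Hence the curve tends to $v=\infty$, that is, to the double zero
$\phi=-\pi+i\log\beta$ of $w_0$. Together with its mirror image it forms
$\Gamma_0$. It meets $\Re\phi\in\pi\ZZ$ only where $r=r_1$ or $r=0$, so it lies in
$\SSS$. This proves item 1.

\emph{Step 2: an angle inequality.} Put $k=N/r$, $S=1-r^2$, $M=kS$ and
$\gamma=\arg r$. By Step 1, $\gamma\in(-\pi/2,\pi)$. We claim that
\begin{equation}\label{eq:angle}
\arg M:=\arg N-\gamma+\arg S>0\qquad\text{and}\qquad\gamma<\pi/2 .
\end{equation}
Both inequalities hold for small $x$. If $\gamma=\pi/2$, then $S>0$ and
$\arg M<0$. So it suffices to exclude a first zero of $\arg M$.

At such a zero, $M>0$ and $\Im M'\le0$. Also $0<\gamma<\pi/2$, because
$\gamma\le0$ would give $\arg S\ge0$. Let $\vartheta=\arg k=-\arg S>0$ and
$\alpha=-\arg(1-r)$. Then
\[
\alpha=\vartheta+\arg(1+r)<\vartheta+\gamma=\arg N<\pi/2 .
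\]
The first formula in \eqref{eq:v} can be rewritten as
\[
\frac{(1-r)^2(2+r)}r=(C-3)+2Gk-Nr(2+k).
\]
Divide it by $Nr$. The three terms on the right then have arguments
$-2\gamma-\vartheta$, $-2\gamma$ and $-\pi+\arg(2+k)$. All of them lie in
$(-\pi,-2\gamma]$, and so does the argument of their sum. The left hand side has
argument $-\Omega$, where
\[
\Omega=3\gamma+2\alpha+\vartheta-\arg(2+r)\in(0,\,2\gamma+3\pi/2).
\]
Therefore $\Omega<\pi$. Next, $S^2(1-r^3)/r^3$ has argument $-\Omega_1$, where
\[
\Omega_1=3\gamma+\alpha+2\vartheta-\arg(1+r+r^2).
\]
Since $0<\arg(1+r+r^2)<2\gamma$ and $\alpha-\vartheta=\arg(1+r)>\arg(2+r)$, we get
$0<\Omega_1<\Omega<\pi$. On the other hand, \eqref{eq:descent} gives
$kk'=(1+k)^2-r^{-3}$ and $kS'=2(vr-G)$, whence
\[
M'=-\frac{S^2(1-r^3)}{Mr^3}+2k-M+2-2G .
\]
The first two terms have positive imaginary part and the others are real. This
contradicts $\Im M'\le0$ and proves \eqref{eq:angle}.

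\emph{Step 3: item 3.} By the last formula in \eqref{eq:v} and by symmetry, we must
show that
\[
0<\arg N-\gamma+\tfrac12\arg(1-\xi r^2)<\pi .
\]
If $\gamma>0$, then $\arg S\le\arg(1-\xi r^2)\le0$, and the middle term lies
between $\arg M$ and $\arg N$. If $\gamma\le0$, then
$0\le\arg(1-\xi r^2)\le\pi+2\gamma$, and it lies between $\arg N$ and
$\arg N+\pi/2$.\qed

\section{The return map in the complex domain}\label{sec:complex}

Let $\theta_-=-i\log w_*$ and $\theta_+=\theta_-+2\pi/p$. For a small $\kappa>0$,
define
\[
\DD=\Big\{-\kappa<\Re\theta<\frac{2\pi}p+\kappa,\ \Im\theta>-\kappa\Big\}
\setminus\bigcup_\pm\big(\theta_\pm+i[0,\infty)\big).
\]
By \eqref{eq:poisson}, $V$ is holomorphic in $\DD$. Near $\theta_\pm$ we write
$d=\theta-\theta_\pm$, so that $\DD$ is given there by $|\arg(id)|<\pi$. Let
$\widehat\DD$ be the Riemann surface obtained by attaching to $\DD$ the two sectors
\begin{equation}\label{eq:sector}
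0<|d|<\kappa,\qquad|\arg(id)|<3\pi/2 .
\end{equation}

\begin{proposition}\label{prop:map}
The function $V$ and the map $P(\theta,y)=(\hat\theta,\hat y)$ continue
holomorphically as follows.
\begin{enumerate}
\item On any compact subset of $\widehat\DD\times\CC$, for small $\eps$,
\begin{equation}\label{eq:reg}
\hat\theta=\theta+\eps y+\OO(\eps^2),\qquad
\hat y=y-\eps V'(\theta)+\OO(\eps^2).
\end{equation}
\item There are $c>0$, $b_\pm\in\CC$ and $K_0>0$ such that in the sectors
\eqref{eq:sector}
\begin{equation}\label{eq:log}
V'(\theta)=-c/d+\OO(|d|^{-1/2})
\end{equation}
and, if $|d|\ge K_0\eps(1+|y|)$,
\begin{equation}\label{eq:sing}
\begin{split}
\hat\theta&=\theta+\eps y+\OO\big(\eps^2/|d|\big),\\
\hat y&=y-\eps V'(\theta)+\frac{\eps c}{d-b_\pm\eps y}-\frac{\eps c}d
+\OO\Big(\frac{\eps^2|y|}{|d|^{3/2}}+\frac{\eps^3}{|d|^3}\Big).
\end{split}
\end{equation}
\end{enumerate}
\end{proposition}

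We prove this by integrating \eqref{eq:ode} along complex paths.

\subsection{The integration paths}

For complex $\theta$, let $Z_\theta$ and $W_\theta$ be the sets of $\phi\in\SSS$ at
which $e^{i\theta}z_0\in[1,\infty)$ and $e^{-i\theta}w_0\in[1,\infty)$,
respectively. They are closed in $\SSS$, and they are disjoint because
$z_0w_0=r^2$. On $\SSS_\theta=\SSS\setminus(Z_\theta\cup W_\theta)$ the function $R$
is holomorphic, with principal square roots. Let
$\Gamma=\bigcup_{j\in\ZZ}(\Gamma_0+2\pi j)$.

\begin{lemma}\label{lem:contour}
For $\theta\in\DD$ there is a path in $\SSS_\theta$ from $\phi_0$ to
$\phi_0+2\pi p$, unique up to homotopy. For $\theta\in\DD$ near $\theta_\pm$ it can
be taken to consist of two fixed paths in $\SSS_{\theta_\pm}$, joined by a short
arc of $\Gamma$ around a point $\phi_\pm\in\phi_*+2\pi\ZZ$ with
$e^{-i\theta_\pm}w_0(\phi_\pm)=1$.
\end{lemma}

\begin{proof}
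The set $\SSS_\theta$ is defined by requiring three entire functions to avoid
$[1,\infty)$. By the argument principle, it contains the interior of each of its
Jordan curves. This gives uniqueness.

For existence we use Janiszewski's theorem: if neither of two disjoint closed
subsets of $\SSS\cong\RR^2$ separates two given points, then their union does not
separate them. The real axis avoids $Z_\theta$, since $e^\kappa a(1+\ecc)<1$. To
avoid $W_\theta$, go vertically from $\phi_0$ to $\phi_0+i\log\beta$, follow $p$
arcs of $\Gamma$, and return vertically to the real axis. On the vertical segments
$0\le r<1$ and $\arg w_0=\pi+\nu\phi_0$, so they avoid $W_\theta$ by
\eqref{eq:phi0}. On $\Gamma_0+2\pi j$ we have $w_0\in e^{2\pi ij\nu}[0,w_*]$, so
$\Gamma$ avoids $W_\theta$ for $\theta\in\DD$.

For $\theta=\theta_\pm$, this last path meets $W_\theta$ at exactly one point
$\phi_\pm$. By item 2 of Lemma~\ref{lem:path}, we have $0<z=r^2/w<1$ on the vertical
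segment from $\phi_\pm$ to the real axis. Hence neither $W_\theta$ nor $Z_\theta$
separates $\phi_0$ from a point of $\Gamma$ just before $\phi_\pm$. The same holds
for $\phi_0+2\pi p$ and a point just after $\phi_\pm$. Janiszewski's theorem gives
the two fixed paths.
\end{proof}

\subsection{Estimates along the paths: Proof of Proposition~\ref{prop:map}}

A path given by Lemma~\ref{lem:contour} also serves for nearby values of $\theta$.
By uniqueness up to homotopy, the resulting local definitions of $P$ agree on
compact sets when $\eps$ is small. For real $\theta$ they give the real return map.
Define, with $X$ frozen along the path,
\[
\mathcal V(X,\mu)=\frac1{2\pi q}\int\pa_\theta R\;\pa_\phi t\,d\phi,\qquad
\text{so that}\qquad\mathcal V(\theta,0,G_0,0)=V'(\theta).
\]
We also note that
\begin{equation}\label{eq:twist}
\pa_Y\Big(-\frac m{2\tilde a}\Big)=-\frac{1+\OO(|Y|+\mu)}{6\pi qa}.
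\end{equation}

On compact sets, $X$ changes by $\OO(\mu)$ along the path, and the increment of $G$
is $2\pi q\mu V'(\theta)+\OO(\mu\eps)$. The values of $R$ at the two ends differ by
$\OO(\eps)$. Conservation of \eqref{eq:J}, together with \eqref{eq:twist}, gives
\eqref{eq:reg}.

Now let $\theta$ be close to $\theta_\pm$. Near $\phi_\pm$ introduce a coordinate
$u$, real on $\Gamma$, by $e^{-i\theta_\pm}w_0=e^{-u^2}$. Then
$e^{-i\theta}w_0=e^{-id-u^2}$. Replace the short arc $[-u_0,u_0]$ by the diameter
of the disc $|u|\le u_0$ with direction $\frac12\arg(id)$, completed by two arcs of
the boundary circle. For $|\arg(id)|<\pi$ this path still lies in $\SSS_\theta$. It
varies continuously with $d$ over the whole sector \eqref{eq:sector}, and so it
continues $V$ and $P$ to that sector, with \eqref{eq:reg} valid on its compact
subsets. If $\kappa\ll u_0^2$, then $|id+u^2|\asymp|d|+|u|^2$ on the new part of
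the path. The two fixed parts contribute bounded terms to all the integrals below.

Let $\Delta$ be the polydisc in the variables $(X,\mu)$ with center
$(\theta,0,G_0,0)$ and radius $\kappa_1|d|$, where $\kappa_1$ is a small constant.
Put $D(X,\mu)=i\log w|_{u=0}$. In $\Delta$ we have $|D-d|\lesssim\kappa_1|d|$, and
along the new part of the path
\[
1-w=(iD+u^2)\big(1+\OO(|u|+|d|)\big),\qquad z=r(\phi_*)^2+\OO(|u|+|d|).
\]
Recall that $0<r(\phi_*)<1$. It follows that
$|\nabla R|\lesssim(|d|+|u|^2)^{-3/2}$, and that
\[
\pa_\theta R\;\pa_\phi t\,d\phi=c_1(iD+u^2)^{-3/2}\big(1+\OO(|u|+|d|)\big)\,du,
\qquad c_1\ne0 .
\]
Since $\int(iD+u^2)^{-3/2}du=2/(iD)+\OO(1)$, we obtain
\begin{equation}\label{eq:calV}
\mathcal V=-c/D+\OO(|d|^{-1/2})\quad\text{in }\Delta,\qquad c\neq0 .
\end{equation}
At the center of $\Delta$ this is \eqref{eq:log}. The constant $c$ is the same for
both singularities because $V$ is periodic. It is positive because
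$V=-c\log(id)+\OO(1)$ and, by \eqref{eq:poisson}, $V>0$ on $[0,\theta_-)$.

Let $X_0=(\theta,Y,G)$ be the initial point. By \eqref{eq:J} and \eqref{eq:twist},
$G-G_0=-Y/(6\pi qa)+\OO(|Y|^2+\mu)$. Hence
$D(X_0,\mu)=d-b_\pm Y+\OO(|Y|^2+\mu)$ for some constants $b_\pm$. If $K_0$ is large,
then $|Y|+\mu/|d|\ll\kappa_1|d|$. A Cauchy estimate for the remainder in
\eqref{eq:calV} gives
\[
\mathcal V(X_0,\mu)=V'(\theta)+\frac cd-\frac c{d-b_\pm Y}
+\OO\Big(\frac{|Y|}{|d|^{3/2}}+\frac\mu{|d|^2}\Big).
\]
The integral of $|\nabla R|$ along the path is $\OO(1/|d|)$. So the solution of
\eqref{eq:ode} satisfies $X-X_0=\OO(\mu/|d|)$ and stays well inside $\Delta$. This
proves the formula for $\hat\theta$. By Cauchy estimates, freezing $X$ in the right
hand side of \eqref{eq:ode} and dropping the denominator produces an error
$\OO\big(\mu^2|d|^{-2}(|d|+|u|^2)^{-3/2}\big)$. Therefore the increment of $G$ is
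\[
2\pi q\,\mu\,\mathcal V(X_0,\mu)+\OO(\mu^2/|d|^3).
\]
The function $R$ is regular at the two ends of the path, and its values there
differ by $\OO(|Y|+\mu/|d|)$. Using \eqref{eq:J} and \eqref{eq:twist} again,
\[
\hat Y-Y=-\eps^2\,\mathcal V(X_0,\mu)+\OO\big(\mu|Y|/|d|+\mu^2/|d|^3\big).
\]
Dividing by $\eps$ gives \eqref{eq:sing}.\qed

\section{The splitting of the separatrices}\label{sec:split}

Let $U=V(0)-V$ and $H=\frac12y^2-U(\theta)$. By \eqref{eq:poisson},
\[
U(\theta)=4\sin^2\frac{p\theta}2\int
\frac{\rho(1+\rho)\,d\mathfrak m(\rho)}{(1-\rho)(1-2\rho\cos p\theta+\rho^2)} .
\]
In $\DD$ the integral is either positive or non-real. So $y_0=\sqrt{2U}$, chosen
positive on $(0,2\pi/p)$, is holomorphic in $\widehat\DD$. Its only zeros are $0$
and $2\pi/p$, and they are simple.

By \eqref{eq:reg}, $P$ has hyperbolic fixed points $O_j=(2\pi j/p,0)+\OO(\eps)$.
Moreover, $P^{\lfloor1/\eps\rfloor}$ converges to the time-one map of $H$ on complex
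neighborhoods of the real separatrices. Local invariant manifolds depend
continuously on the map. Hence $W^u(O_0)$ and $W^s(O_1)$ are holomorphic graphs over
fixed discs around $0$ and $2\pi/p$, and they converge to $y=y_0(\theta)$. The same
holds near any compact part of $(0,2\pi/p)$. The other side of the resonance
corresponds to $W^s(O_0)$, $W^u(O_1)$ and $y=-y_0(\theta)$.

\begin{theorem}\label{thm:split}
For $\tJ\in\KK$ and all small $\eps>0$, the graphs $W^u(O_0)$ and $W^s(O_1)$ do not
coincide near $\theta=\pi/p$. Neither do $W^s(O_0)$ and $W^u(O_1)$.
\end{theorem}

Conjugation by $(\theta,y)\mapsto(2\pi/p-\bar\theta,-\bar y)$ exchanges the two
sides and preserves the form of the estimates in Proposition~\ref{prop:map}. Since
we use nothing else about $P$, it is enough to prove the first statement.

\subsection{The complex separatrix}

Let $\Theta(\tau)$ solve $\dot\Theta=y_0(\Theta)$ with $\Theta(0)=\pi/p$. We
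abbreviate $U(\Theta(\tau))$ as $U$.

\begin{lemma}\label{lem:sep}
There are points $\tau_\pm=\pm\alpha+ih$, with $\alpha,h>0$, such that the following
holds. Given $L>\alpha+2$ and a small enough $\delta>0$, the function $\Theta$
extends holomorphically, with values in $\widehat\DD\setminus\{0,2\pi/p\}$, to
\[
\RRR=\big\{|\Re\tau|\le L+2,\ -\delta\le\Im\tau\le h+\delta,\
\Im(\tau-\tau_\pm)\le|\Re(\tau-\tau_\pm)|\big\}\setminus\{\tau_\pm\},
\]
and to slightly wider sectors at $\tau_\pm$. As $\tau\to\tau_\pm$,
\begin{equation}\label{eq:Theta}
|U|\asymp\big|\log|\tau-\tau_\pm|\big|,\qquad
\Theta-\theta_\pm=(\tau-\tau_\pm)\,\dot\Theta\,\big(1+\OO(1/|U|)\big).
\end{equation}
On the segment $(\tau_-,\tau_+)$ we have $U\notin(-\infty,0]$, and $|\Im U|\to\pi c$
at its ends.
\end{lemma}

\begin{proof}
Let $\Pi=\{0<\Re\theta<\pi/p,\ \Im\theta>0\}$. There $\Im\cos p\theta<0$, so
$\Im U>0$ by \eqref{eq:poisson}, and $y_0$ lies in the open first quadrant. On the
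line $\Re\theta=\pi/p$ we have $y_0>0$. Also, $V\to0$ as $\Im\theta\to\infty$ with
$\Re\theta$ in a compact part of $(0,\pi/p]$. So on such a part of $\overline\Pi$,
$y_0$ is bounded and $\Re y_0$ is bounded away from zero. Hence every real-time
trajectory of $\dot\theta=y_0(\theta)$ in $\Pi$ reaches the line $\Re\theta=\pi/p$
in finite time. It does so at $\Re\tau=0$, because
$\tau=\int_{\pi/p}^\theta d\theta/y_0$ is purely imaginary on that line. The
symmetry $\Theta(-\bar\tau)=2\pi/p-\overline{\Theta(\tau)}$ then continues it to
$\Re\tau>0$.

For $\Re\tau\ll0$ we have $\Theta=f(e^{\lambda\tau})$, where $\lambda=y_0'(0)>0$ and
$f$ is real analytic and odd with $f'(0)>0$. Put $h=\pi/(2\lambda)$. The lines
$\Im\tau=\mathrm{const}\in(0,h)$ start in $\Pi$, so $\Theta$ is holomorphic along
them, with values in $\DD$. Along $\Im\tau=h$, the solution moves up the imaginary
axis, where $U<0$, and reaches $\theta_-$ at a finite time $\tau_-$.

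In the sector \eqref{eq:sector} at $\theta_-$, formula \eqref{eq:log} gives
$U=c\log(id)+c'+\OO(|d|^{1/2})$ with $c'\in\RR$, and $\arg y_0\to\pi/2$ as $d\to0$.
Integrating by parts,
\[
\tau-\tau_-=\int_{\theta_-}^\theta\frac{d\theta}{y_0}
=\frac d{y_0}\big(1+\OO(1/|U|)\big).
\]
Thus the map $\log d\mapsto\log(\tau-\tau_-)$ has derivative $1+o(1)$ on a
half-strip, and it is injective for small $d$. Moreover,
$\arg(\tau-\tau_-)=\arg(id)-\pi+o(1)$. Inverting it, we define $\Theta$ for small
$\tau-\tau_-$ with $-4\pi/3\le\arg(\tau-\tau_-)\le\pi/3$, and we obtain
\eqref{eq:Theta}.

On the horizontal ray to the right of $\tau_-$ we have $\Im U\to\pi c>0$ as
$\tau\to\tau_-$. So $\Re\dot\Theta>0$ there, and the trajectory enters $\Pi$. By the
first paragraph it reaches $\Re\theta=\pi/p$ at $\Re\tau=0$. Hence
$\alpha=-\Re\tau_->0$, and the trajectory arrives at $\theta_+$ at time $\tau_+$.
The existence of $\delta$ follows by compactness.
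\end{proof}

The function $1/U$ is bounded on $\RRR$. Fix $\bar H>0$ with $\bar H/|U|\le1/20$
there. For $|H|<\bar H$, the time that the flow of the pendulum needs to go from
$\theta_-$ to $\theta_+$ with energy $H$ is
\[
T(H)=\int_{\tau_-}^{\tau_+}\Big(1+\frac HU\Big)^{-1/2}d\tau .
\]

\begin{lemma}\label{lem:T}
The holomorphic function $T$ is not constant.
\end{lemma}

\begin{proof}
On $[\tau_-,\tau_+]$ the function $1/U$ is continuous and avoids $(-\infty,0)$. So
$T$ continues analytically along $H\in[0,\infty)$. For these $H$, near the ends of
the segment,
$|1+H/U|\ge|\Im U|/|U|\gtrsim1/\big|\log|\tau-\tau_\pm|\big|$. By dominated
convergence, $T(H)\to0$ as $H\to+\infty$. But $T(0)=2\alpha>0$.
\end{proof}

\subsection{The return map in time--energy variables}

We lift $P$ to the variables $(\tau,H)$ given by $\theta=\Theta(\tau)$ and
$y=\dot\Theta(\tau)\sqrt{1+H/U}$. Set
\[
\chi^\pm=\frac{\tau-\tau_\pm}\eps,\qquad\chi=\min_\pm|\chi^\pm|,\qquad
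\psi_\pm(x)=\frac1{x-b_\pm}-\log\Big(1+\frac1x\Big)=\OO(|x|^{-2}).
\]

\begin{lemma}\label{lem:nf}
There is $K_1$ such that, for small $\eps$, the map $P$ is holomorphic at all
$(\tau,H)$ with $\tau\in\RRR$, $\chi\ge K_1$ and $|H|\le\bar H$. There it satisfies
\begin{equation}\label{eq:nf}
\begin{split}
\hat\tau&=\tau+\eps\sqrt{1+H/U}+\OO\big(\eps\,\chi^{-1}|U|^{-1}\big),\\
\hat H&=H+c\,\psi_-(\chi^-)+c\,\psi_+(\chi^+)+\OO\big(\chi^{-2}|U|^{-1}\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Outside small fixed discs around $\tau_\pm$ we have $\chi\asymp1/\eps$ and
$|U|\asymp1$, and \eqref{eq:nf} follows from \eqref{eq:reg}.

In the disc around $\tau_\pm$ put $\varpi=1/|U|\asymp|y|^{-2}$, and note that
$|d|^{1/2}\lesssim\varpi$. By \eqref{eq:Theta},
$x:=d/(\eps y)=\chi^\pm(1+\OO(\varpi))$. So \eqref{eq:sing} applies if $K_1$ is
large, and it gives
\begin{gather*}
\hat\theta-\theta=\eps y\big(1+\OO(\varpi/\chi)\big),\qquad
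(\hat y-y)^2=\OO(\varpi/\chi^2),\\
y(\hat y-y)=-\eps yV'(\theta)+\frac c{x-b_\pm}-\frac cx+\OO(\varpi/\chi^2).
\end{gather*}
Since $y_0'/y_0=\OO(\varpi/|d|)$, the relative variation of $y_0$ between $\theta$
and $\hat\theta$ is $\OO(\varpi/\chi)$. This proves the formula for
$\hat\tau-\tau=\int_\theta^{\hat\theta}d\theta/y_0$. By \eqref{eq:log} and a Cauchy
estimate, $V''=c/d^2+\OO(|d|^{-3/2})$. Hence
\[
V(\hat\theta)-V(\theta)=\eps yV'(\theta)+\frac cx-c\log\Big(1+\frac1x\Big)
+\OO(\varpi/\chi^2).
\]
Adding up, $\hat H-H=c\,\psi_\pm(x)+\OO(\varpi/\chi^2)$. Both
$\psi_\pm(x)-\psi_\pm(\chi^\pm)$ and $\psi_\mp(\chi^\mp)=\OO(\eps^2)$ are absorbed
by the error.
\end{proof}

The total effect of one passage below $\tau_\pm$ is described by the function
\begin{equation}\label{eq:Psi}
\Psi_\pm(\ell)=\sum_{j\in\ZZ}\psi_\pm(\ell+j)=\pi\cot\pi(\ell-b_\pm)-i\pi
=\frac{2\pi i}{e^{2\pi i(\ell-b_\pm)}-1},
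\end{equation}
defined for $-\Im\ell$ large. It is not constant and has no zeros. We put
$\Psi_\pm(-i\infty)=0$.

\subsection{Absence of saddle connections: Proof of Theorem~\ref{thm:split}}

Suppose that $W^u(O_0)$ and $W^s(O_1)$ coincide along a sequence of parameters with
$\eps\to0$ and $\tJ\in\KK$. We may assume that $\tJ$ converges. All limits below are
taken along subsequences, and in them $c$, $\Psi_\pm$, $T$ refer to the limit value
of $\tJ$.

Fix $L$ so large that the local manifolds are holomorphic graphs $H=H^u(\tau)$ over
$\RRR\cap\{|\Re\tau+L|\le2\}$ and $H=H^s(\tau)$ over $\RRR\cap\{|\Re\tau-L|\le2\}$.
Both functions tend to $0$ with $\eps$. For $\zeta$ in
\[
\mathcal Z=\{|\Re\zeta+L|<1,\ -\delta/2<\Im\zeta<h+\delta/2\},
\]
let $(\tau_n,H_n)$, with $0\le n\le\bar n=\lfloor2L/\eps\rfloor$, be the orbit of
$(\zeta,H^u(\zeta))$. The \emph{clearance} of a point is
$\min_\pm(|\Re\chi^\pm|-\Im\chi^\pm)$. It is at most $\sqrt2\chi$.

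\emph{Step 1: a priori bounds.} Let $K$ be a large constant. As long as the orbit
stays in $\RRR\times\{|H|\le\bar H\}$ with clearance larger than $K/2$, formula
\eqref{eq:nf} gives
\begin{equation}\label{eq:step}
|\chi^\pm_{n+1}-\chi^\pm_n-1|\le1/10 .
\end{equation}
Hence $\sum\chi_n^{-2}\lesssim1/K$. Using \eqref{eq:nf} again, first $|H_n|$ and
then $|\tau_n-\zeta-n\eps|$ are $\OO(1/K)+o(1)$. We fix $K$ so that, for small
$\eps$,
\begin{equation}\label{eq:apriori}
|H_n|\le\bar H/2,\qquad|\tau_n-\zeta-n\eps|\le\delta/20 .
\end{equation}
By induction, the orbit is defined and satisfies these bounds until its clearance
drops to $K/2$.

Call $\zeta$ \emph{admissible} if the orbit has clearance larger than $K$ for all
$n\le\bar n$, and let $\mathrm{cl}(\zeta)$ be its least clearance. The admissible
set is open. Let $\AAA_\eps$ be its component containing $-L$. For real $\zeta$ near
$-L$ the orbit lies on $W^s(O_1)$. By the identity theorem,
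\begin{equation}\label{eq:homoclinic}
H_{\bar n}=H^s(\tau_{\bar n})\qquad\text{for all }\zeta\in\AAA_\eps .
\end{equation}

\emph{Step 2: limits of homoclinic orbits.} Take any sequence of points
$\zeta\in\AAA_\eps$, and any indices $n_\pm$ such that $\Re\chi^\pm_{n_\pm}$ is
bounded. Along a subsequence, $\chi^\pm_{n_\pm}\to\ell_\pm\in\CC\cup\{-i\infty\}$.
Put $B=1+|b_-|+|b_+|$. We claim the following.
\begin{itemize}
\item[(a)] $\min_\pm(-\Im\ell_\pm)\le\lim\mathrm{cl}(\zeta)\le
\min_\pm(-\Im\ell_\pm)+\frac12$.
\item[(b)] If one of $\ell_\pm$ is finite, then both are, and
$|\Im\ell_+-\Im\ell_-|\le B$.
\item[(c)] In that case, $T(c\Psi_-(\ell_-))$ is real.
\end{itemize}

By \eqref{eq:step},
\begin{equation}\label{eq:dom}
|\Re\chi_n^\pm|-\Im\chi^\pm_n\ge-\Im\chi^\pm_{n_\pm}+\tfrac45|n-n_\pm|-\OO(1).
\end{equation}
If $\ell_\pm$ is finite, then $\chi^\pm_{n_\pm+j}\to\ell_\pm+j$ for each fixed $j$,
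by \eqref{eq:nf} and because $|U|\to\infty$ at $\tau_\pm$. These two facts give (a).

They also give $\sum_n\psi_\pm(\chi_n^\pm)\to\Psi_\pm(\ell_\pm)$ by dominated
convergence, whether $\ell_\pm$ is finite or not. The sum of the errors
$\chi_n^{-2}|U|^{-1}$ tends to zero. Indeed, the terms with $\chi_n\le\eps^{-1/2}$
contribute $\OO(1/|\log\eps|)$, and the others contribute $\OO(\eps^{1/2})$. Now
$H_0\to0$, and $H_{\bar n}\to0$ by \eqref{eq:homoclinic}. Therefore
\[
\Psi_-(\ell_-)+\Psi_+(\ell_+)=0 .
\]
Since $-\Im\ell_\pm\ge K-\frac12$ and $K$ is large, \eqref{eq:Psi} yields (b).

The same summation shows that $H_n\to F:=c\Psi_-(\ell_-)$, uniformly for $\Re\tau_n$
in compact subsets of $(-\alpha,\alpha)$. Let
$\Phi(\tau)=\int_{\tau_-}^\tau(1+F/U)^{-1/2}d\tau$. This function is holomorphic on
$\RRR$ and has bounded derivative. By \eqref{eq:nf}, the increment
$\Phi(\tau_{n+1})-\Phi(\tau_n)$ is $\eps(1+o(1))$ for these $n$, and it is
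$\OO(\eps)$ for all $n$. As $\tau_{n_\pm}\to\tau_\pm$, we get
$T(F)=\Phi(\tau_+)=\lim\eps(n_+-n_-)\in\RR$. This is (c).

\emph{Step 3: an open set of limits.} Move $\zeta$ up along the segment from $-L$ to
$-L+i(h+\delta/4)$. At the start, $\mathrm{cl}(\zeta)\asymp1/\eps$. The end point is
not admissible, since by \eqref{eq:apriori} its orbit would pass above $\tau_-$. By
continuity, the segment contains a point $\zeta_\eps\in\AAA_\eps$ with
$\mathrm{cl}(\zeta_\eps)=K+B+5$. Apply Step 2 to this sequence. By (a) and (b), the
limit $\ell_-$ is finite. Call it $\ell^0$. It satisfies $-\Im\ell^0\ge K+B+4$.

Keep the index $n_-$ chosen for $\zeta_\eps$. Consider the holomorphic function
$f_\eps(\zeta)=\chi^-_{n_-}(\zeta)$ on $\AAA_\eps$, and the set
\[
\AAA'_\eps=\{\zeta\in\AAA_\eps:\ |f_\eps(\zeta)-f_\eps(\zeta_\eps)|\le1\}.
\]
For any sequence in $\AAA'_\eps$, Step 2 gives $-\Im\ell_-\ge K+B+3$, and then
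$-\Im\ell_+\ge K+3$ by (b). So, by (a), $\mathrm{cl}\ge K+2$ on $\AAA'_\eps$ for
small $\eps$. By \eqref{eq:apriori} we also have
$|\zeta-\zeta_\eps|\le\delta/10+\eps$ on this set, which thus stays away from
$\pa\mathcal Z$. Hence $\AAA'_\eps$ is a compact subset of $\AAA_\eps$, and in
particular $f_\eps$ is not constant. The image $f_\eps(\AAA'_\eps)$ is then
relatively open and closed in the open unit disc around $f_\eps(\zeta_\eps)$, so it
contains this disc.

Consequently, every $\ell$ with $|\ell-\ell^0|<1$ occurs as a limit $\ell_-$ in
Step 2. By (c), the holomorphic function $T(c\Psi_-(\ell))$ is real on a disc, and
hence constant. This contradicts \eqref{eq:Psi} and Lemma~\ref{lem:T}.\qed

\subsection{Transverse homoclinic orbits: Proof of Theorem~\ref{thm:hom} and
Proposition~\ref{prop:cont}}

For bounded real $y$ we have $\PP(\theta,y)=(\theta-2\pi\nu,y)+\OO(\eps)$. So the
points $O_j$ form a single periodic orbit of $\PP$, and $Y=\OO(\mu)$ along it. This
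gives item 1 of Theorem~\ref{thm:hom}.

The reversor acts on the section by $(\theta,y)\mapsto(2\nu\phi_0-\theta,y)$.
Composing it with a suitable power of $\PP$, we get an analytic involution which is
$\OO(\eps)$-close to $(\theta,y)\mapsto(2\pi/p-\theta,y)$ and maps $W^u(O_0)$ to
$W^s(O_1)$. The graph $W^u(O_0)$ crosses its fixed curve transversally. Near the
crossing, take analytic coordinates in which the involution is
$(u,v)\mapsto(-u,v)$. The two manifolds are graphs $v=f(u)$ and $v=f(-u)$. Their
difference is odd, and by Theorem~\ref{thm:split} it is not identically zero. So it
vanishes at $u=0$ to a finite odd order $k$. The other side is treated in the same
way. This proves item 2.

For item 3 we recall the argument of \cite{Co,CR}. By Moser's theorem \cite{Mo}, an
analytic area preserving map has, in suitable analytic coordinates near a saddle,
the form
\begin{equation}\label{eq:moser}
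(\xi,\eta)\mapsto(\Lambda\xi,\Lambda^{-1}\eta),\qquad\Lambda=\Lambda(\xi\eta),\quad
|\Lambda|>1 .
\end{equation}
Let $\Lambda_0=\Lambda(0)$, which here is positive. The homoclinic orbit contains
points $(0,\eta_0)$ and $(\xi_0,0)$ with $\xi_0\eta_0\neq0$. Since $k$ is odd, the
arc of $W^u$ through the first and the arc of $W^s$ through the second have regular
analytic parameterizations $(u^k,\eta_0+\OO(u))$ and $(\xi_0+\OO(v),v^k)$. The
$n$-th iterate of the first arc meets the second when
\[
\Lambda^nu^k=\xi_0+\OO(v),\qquad\Lambda^nv^k=\eta_0+\OO(u),\qquad
\Lambda=\Lambda_0+\OO(u^k).
\]
Put $(u,v)=\Lambda_0^{-n/k}(u_1,v_1)$. As $n\to\infty$, the system converges locally
in $C^1$ to $u_1^k=\xi_0$, $v_1^k=\eta_0$, which has a nondegenerate real solution.
So each large $n$ gives a transverse homoclinic orbit. These orbits stay close to
the periodic orbit and to the primary homoclinic orbit. Thus $y$ is bounded along
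them, and $\tilde a=a+\OO(\sqrt\mu)$. Theorem~\ref{thm:hom} is proven.

Under the hypotheses of Proposition~\ref{prop:cont}, take a local section through
the symmetric homoclinic point which is invariant under the reversor. The two
manifolds are again graphs $v=f(\pm u)$, and $f$ is locally analytic in
$(\mu,\tJ)$. They coincide exactly when all the odd Taylor coefficients of $f$
vanish. This condition defines a closed analytic subset of $\mathcal U$, which is
proper by Theorem~\ref{thm:hom}. Outside it the contact has finite odd order, and
the previous paragraph applies.\qed

\section{The normally hyperbolic invariant lamination}\label{sec:NHIL}

In this section $\mu$ is fixed and $t$ is again the physical time.

\subsection{The eccentricity as a central variable}

Put $E=e_0e^{it}$ and write the eccentric anomaly of Jupiter as $t+\varphi$.
Kepler's equation reads $\varphi=\Im(Ee^{i\varphi})$, and
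\[
x_0e^{-it}=\frac{1+\sqrt{1-|E|^2}}2\,e^{i\varphi}-\bar E
+\frac{\bar E^2e^{-i\varphi}}{2\big(1+\sqrt{1-|E|^2}\big)} .
\]
So \eqref{eq:H} depends on $(e_0,t)$ only through $E$, and it is real analytic at
$E=0$. Adding the equation $\dot E=iE$, we regard all the elliptic problems as one
autonomous system.

The hypotheses of Theorem~\ref{thm:NHIL} persist on a slightly larger interval
$[I'_-,I'_+]$. In the equations for $(\bx,\by)$ we multiply $E$ by a smooth function
of $I$ which equals $1$ near $[I_-,I_+]$ and $0$ near $I'_\pm$. For fixed $n$ and
small $e_*$, this does not alter the separatrix map at points with
$I\in[I_-,I_+]$. The central variable will be
\[
\mathsf c=(I,E/e_*)\in\mathcal M=[I'_-,I'_+]\times\overline{\mathbb D},
\]
where $\mathbb D$ is the unit disc.

\subsection{The separatrix map in cross form}

Take an analytic section transverse to the periodic orbits. On it, take coordinates
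$(\xi,\eta,I)$ in which the circular return map is \eqref{eq:moser} with
$\Lambda=\Lambda(\xi\eta,I)$; Moser's coordinates depend analytically on
parameters. On a complex neighborhood of the periodic points,
$|\Lambda|\ge\Lambda_*>1$.

The homoclinic orbit $i\in\{0,1\}$ contains a point of $\{\eta=0\}$ and a later
point of $\{\xi=0\}$. The flow defines a \emph{gluing map} $\GG_i$ between their
neighborhoods. By transversality, $x=\xi\circ\GG_i$, $y=\eta$ and $I$ are
coordinates in a small box $\BB_i=\{|x|,|y|\le\rho\}$ around the first point. We
take the two boxes disjoint. In $\BB_i$ write $\xi=\xi_i(x,y,I)$ and
$\eta\circ\GG_i=\eta_i(x,y,I)$. The separatrix map $\SM$ is defined on a part of
$\BB_i$ as $\GG_i$ followed by $n$ returns to the section. For $E\ne0$ we use the
same section and coordinates and follow the perturbed flow.

\begin{lemma}\label{lem:cross}
Let $n$ be large and $e_*=e_*(n)$ small. There are functions $X_{ij}$, $Y_{ij}$,
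$C_{ij}$ of $(\hat x,y,\mathsf c)\in[-\rho,\rho]^2\times\mathcal M$ such that $\SM$
sends $(x,y,\mathsf c)\in\BB_i$ to $(\hat x,\hat y,\hat{\mathsf c})\in\BB_j$ whenever
\[
x=X_{ij}(\hat x,y,\mathsf c),\qquad\hat y=Y_{ij}(\hat x,y,\mathsf c),\qquad
\hat{\mathsf c}=C_{ij}(\hat x,y,\mathsf c).
\]
Each $C_{ij}(\hat x,y,\cdot)$ is a diffeomorphism of $\mathcal M$. In the $C^{2l}$
norm with respect to all variables, $X_{ij}$ and $Y_{ij}$ are
$\OO(\Lambda_*^{-n})$. In the same norm, $C_{ij}$, its inverse in $\mathsf c$, and
the flight time are bounded by a power of $n$.
\end{lemma}

\begin{proof}
For $e_*=0$ the equations are
\[
x=\Lambda^{-n}\xi_j(\hat x,\hat y,I),\qquad\hat y=\Lambda^{-n}\eta_i(x,y,I),\qquad
\Lambda=\Lambda\big(x\,\eta_i(x,y,I),I\big).
\]
They define a contraction in $(x,\hat y)$, for $(\hat x,y,I)$ in a fixed complex
neighborhood. The solution is holomorphic and $\OO(\Lambda_*^{-n})$. The flight time
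$\mathcal T$ is holomorphic and $\OO(n)$, and $C_{ij}$ keeps $I$ fixed and rotates
the disc by the angle $\mathcal T$. Cauchy estimates give the bounds.

For fixed $n$ and small $e_*$, the implicit function theorem gives functions that
are as close as we wish to these in $C^{2l}$. The perturbed map
$C_{ij}(\hat x,y,\cdot)$ preserves $|E|$, and it preserves $I$ near $I'_\pm$. So it
is still a diffeomorphism of $\mathcal M$.
\end{proof}

\subsection{The graph transform: Proof of Theorem~\ref{thm:NHIL}}

Consider families $(x_\omega,y_\omega)_{\omega\in\Sigma}$ of functions on
$\mathcal M$ with $C^{2l}$ norm at most $\Lambda_*^{-n/2}$. The equation
\[
\hat{\mathsf c}=C_{\omega_0\omega_1}\big(x_{\sigma\omega}(\hat{\mathsf c}),
y_\omega(\mathsf c),\mathsf c\big)
\]
can be solved by contraction both for $\hat{\mathsf c}$ and, after inverting
$C_{\omega_0\omega_1}$, for $\mathsf c$. It therefore defines a diffeomorphism
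$\hat{\mathsf c}=g_\omega(\mathsf c)$ of $\mathcal M$. The $C^{2l}$ norms of
$g_\omega^{\pm1}$ are bounded by a power of $n$. So are their Lipschitz constants
with respect to the family, in the $C^0$ norm. Define a new family by
\[
\tilde x_\omega(\mathsf c)=X_{\omega_0\omega_1}\big(x_{\sigma\omega}(\hat{\mathsf c}),
y_\omega(\mathsf c),\mathsf c\big),\qquad
\tilde y_{\sigma\omega}(\hat{\mathsf c})=Y_{\omega_0\omega_1}
\big(x_{\sigma\omega}(\hat{\mathsf c}),y_\omega(\mathsf c),\mathsf c\big),
\]
where $\hat{\mathsf c}=g_\omega(\mathsf c)$. By Lemma~\ref{lem:cross}, the $C^{2l}$
norm of the new family and the $C^0$ Lipschitz constant of this transformation are
at most $\Lambda_*^{-n}$ times a power of $n$. For large $n$ both are smaller than
$\Lambda_*^{-n/2}$.

Iterate the transformation, starting from zero. The $k$-th iterate depends only on
$\omega_{-k},\dots,\omega_k$. It differs from the next one by
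$\OO(\Lambda_*^{-nk/2})$ in $C^0$ and hence, by interpolation, by
$\OO(\Lambda_*^{-nk/4})$ in $C^l$. Take $n$ so large that $\Lambda_*^{n/4}>2$. Then
the limit $\Xi_\omega=(x_\omega,y_\omega)$ is $C^l$, and it is Lipschitz in $\omega$
for the $C^l$ norm. The same argument applies to the increment $\mathcal I_\omega$
of $I$ under $g_\omega$ and to the flight time $\mathcal T_\omega$. Since the
circular problem preserves $I$, we have $\mathcal I_\omega(I,0)=0$.

By construction, $\SM$ maps the graph of $\Xi_\omega$ in $\BB_{\omega_0}$ onto the
graph of $\Xi_{\sigma\omega}$ in $\BB_{\omega_1}$. The itinerary of any point of the
first graph is $\omega$, so distinct graphs are disjoint. Setting $E=e_0e^{is}$
gives the embedding $\iota$ and the formula for $\mathcal F$. The statement on the
harmonics follows from Taylor's formula in $(E,\bar E)$, because
$E^j\bar E^{k-j}=e_0^ke^{i(2j-k)s}$.

It remains to check normal hyperbolicity. On the quotient of the tangent space by
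the tangent space of a leaf, use the coordinates
$v^u=dx-Dx_\omega\,d\mathsf c$ and $v^s=dy-Dy_\omega\,d\mathsf c$. Differentiating
the cross form and using the bound on $D\Xi_\omega$, we find that a vector and its
image satisfy
\[
|v^u|+|\hat v^s|\le\Lambda_*^{-n/3}\big(|\hat v^u|+|v^s|\big).
\]
So the cone $|v^s|\le|v^u|$ is strictly invariant under $\SM$, and the cone
$|v^u|\le|v^s|$ is strictly invariant under $\SM^{-1}$. In both cases vectors are
expanded by a factor at least $\frac12\Lambda_*^{n/3}$. Along the leaves, the
derivatives of $\SM^{\pm1}$ are bounded by a power of $n$ when $e_0$ is small, and
we decrease $e_*$ accordingly. For large $n$ the normal rates dominate the
tangential ones. Hence the hyperbolic splitting of the quotient lifts to invariant
bundles $E^u$ and $E^s$ with the required rates.\qed

\begin{thebibliography}{GKMR26b}

\bibitem[BFGS12]{BFGS} I.~Baldom\'a, E.~Fontich, M.~Guardia, T.~M.~Seara.
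Exponentially small splitting of separatrices beyond Melnikov analysis: rigorous
results. \emph{J. Differential Equations} 253 (2012).

\bibitem[BGG23]{BGG} I.~Baldom\'a, M.~Giralt, M.~Guardia. Breakdown of homoclinic
orbits to $L_3$ in the RPC3BP (II). An asymptotic formula. arXiv:2107.09941.

\bibitem[CR80]{CR} R.~C.~Churchill, D.~L.~Rod. Pathology in dynamical systems III:
analytic Hamiltonians. \emph{J. Differential Equations} 37 (1980).

\bibitem[Con75]{Co} C.~C.~Conley. Twist mappings, linking, analyticity, and
periodic solutions which pass close to an unstable periodic solution. In
\emph{Topological Dynamics}, Benjamin, 1968.

\bibitem[FGKR16]{FGKR} J.~F\'ejoz, M.~Guardia, V.~Kaloshin, P.~Rold\'an. Kirkwood
gaps and diffusion along mean motion resonances in the restricted planar three-body
problem. \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem[FS90]{FS} E.~Fontich, C.~Sim\'o. The splitting of separatrices for
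analytic diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem[Gel99]{Gel} V.~Gelfreich. A proof of the exponentially small
transversality of the separatrices for the standard map. \emph{Comm. Math. Phys.}
201 (1999).

\bibitem[GKMR26a]{GKMR} M.~Guardia, V.~Kaloshin, P.~Mart\'in, P.~Rold\'an.
Computation of a separatrix map and a normally hyperbolic invariant lamination for
the RP3BP. arXiv:2603.19893.

\bibitem[GKMR26b]{GKMR2} M.~Guardia, V.~Kaloshin, P.~Mart\'in, P.~Rold\'an.
Stochastic behavior along mean motion resonances in the restricted planar 3-body
problem. arXiv:2603.19894.

\bibitem[GMS16]{GMS} M.~Guardia, P.~Mart\'in, T.~M.~Seara. Oscillatory motions for
the restricted planar circular three body problem. \emph{Invent. Math.} 203 (2016).

\bibitem[GT08]{GT} V.~Gelfreich, D.~Turaev. Unbounded energy growth in Hamiltonian
systems with a slowly varying parameter. \emph{Comm. Math. Phys.} 283 (2008).

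\bibitem[HPS77]{HPS} M.~Hirsch, C.~Pugh, M.~Shub. \emph{Invariant manifolds}.
Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HW26]{HW} X.~Hu, L.~Wu. Hyperbolic horseshoes in the planar elliptic
restricted three-body problem for all positive primary masses and eccentricities
$0<e<1$. arXiv:2612.23487.

\bibitem[Mos56]{Mo} J.~Moser. The analytic invariants of an area-preserving mapping
near a hyperbolic fixed point. \emph{Comm. Pure Appl. Math.} 9 (1956).

\bibitem[Ush80]{U} S.~Ushiki. Sur les liaisons-cols des syst\`emes dynamiques
analytiques. \emph{C. R. Acad. Sci. Paris} 291 (1980).

\bibitem[Vis06]{V} D.~Viswanath. Stable manifolds and homoclinic points near
resonances in the restricted three-body problem. arXiv:math/0508246.

\bibitem[Wat44]{W} G.~N.~Watson. \emph{A treatise on the theory of Bessel
functions}. Second edition, Cambridge University Press, 1944.

\end{thebibliography}
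\end{document}
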